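# Birationally superrigid Fano varieties need not be K-stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct a birationally superrigid Fano variety with terminal quotient singularities that is not K-polystable. For $n\ge5$ it is not K-semistable. The $\alpha$- and $\delta$-invariants of these varieties tend to zero doubly exponentially in $n$. This disproves a conjecture of Kim, Okada and Won and answers a question of Stibitz and Zhuang negatively.

## 1. Introduction

We work over $\mathbb C$. A *Fano variety* is a projective $\mathbb Q$-factorial terminal variety $X$ with $-K_X$ ample. A Fano variety of Picard number one is *birationally rigid* if it is the only Mori fibre space in its birational class. It is *birationally superrigid* if moreover $\operatorname{Bir}(X)=\operatorname{Aut}(X)$. The following conjecture grew out of work of Odaka and Okada [OO] on Fano manifolds.

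**Conjecture** (Kim–Okada–Won [KOW1, Conjecture 1.9]). *A birationally rigid Fano variety is K-stable.*

The weaker form for superrigid varieties is stated in [KOW2, §1.1]. Stibitz and Zhuang [SZ] proved that a superrigid Fano variety with $\alpha(X)\ge\frac12$ is K-stable. They asked whether superrigidity forces $\alpha(X)>\frac12$.

The best previous results are the following.

- Smooth Fano complete intersections of index one, codimension $r$ and dimension at least $10r$ are superrigid and K-stable [Zh].
- The conjecture holds for quasi-smooth threefold weighted hypersurfaces [KOW2, CO]. Okada [Ok] recently extended this to all well-formed quasi-smooth threefold weighted complete intersections.
- A superrigid $n$-fold satisfies $\alpha(X)\ge\frac1{n+1}$ if $-K_X$ generates $\operatorname{Cl}(X)$ and $|-K_X|$ is free [SZ].
- Cheltsov, Sarikyan and Zhuang [CSZ] constructed superrigid varieties with $\frac12\le\alpha(X)\le\frac12+\epsilon$ for every $\epsilon>0$. They also answered the equivariant analogue of the question negatively.

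To our knowledge, no superrigid variety with $\alpha(X)<\frac12$ was known.

**Theorem.** *For every $n\ge4$ there is a well-formed quasi-smooth weighted hypersurface $X_n$ of dimension $n$ that is a birationally superrigid Fano variety and is not K-polystable. In particular, $X_n$ has no Kähler–Einstein metric. More precisely:*

1. *The fourfold*
$$X_4=\{x^{594}+y^{108}z_2+z_1^9z_3+z_2^{11}+z_3^3+z_4^2=0\}\subset\mathbb P(1,5,44,54,198,297)$$
*has $\alpha=\frac15$ and $\delta=1$. It is strictly K-semistable.*
2. *For $n\ge5$, $X_n$ is not K-semistable. We have $\alpha(X_5)=\frac17$ and $\delta(X_5)=\frac67$.*
3. *For $n\ge8$, the Fano index $I$ of $X_n$ satisfies*
$$I>2^{2^{\lfloor (n-2)/3\rfloor}},\qquad \alpha(X_n)\le \frac1I,\qquad \delta(X_n)\le\frac{n+1}{I}.$$

By [Ok], dimension four is the least possible among well-formed quasi-smooth weighted complete intersections. Our examples are singular and have index greater than one. We make no claim about the smooth case, the index one case, or arbitrary threefolds.

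**Method.** The starting point is an idea of In-Kyun Kim, Jaehyun Kim and Joonyeong Won [KKW]. They consider del Pezzo hypersurfaces in which one coordinate $x$ has very small weight. The divisor $H=\{x=0\}$ destabilizes the surface. On the other hand, every non-log-canonical anticanonical $\mathbb Q$-divisor must contain $H$, and they use this to exclude anticanonical polar cylinders.

A mobile linear system avoids any given prime divisor, so a support theorem of this kind can also prove superrigidity. For this it must hold on a terminal variety, with "canonical" in place of "log canonical". We achieve both by adding a coordinate of weight equal to the index $I$ and choosing the next weight congruent to $-1$ modulo $I$. The resulting support theorem is Proposition 2.

## 2. Standard facts

Write $A_X(E)$ for the log discrepancy of a prime divisor $E$ over $X$, and similarly for valuations. For a Fano $n$-fold $X$, put
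$$S(E)=\frac1{(-K_X)^n}\int_0^\infty\operatorname{vol}(-K_X-\lambda E)\,d\lambda,\qquad\delta(X)=\inf_E\frac{A_X(E)}{S(E)}.$$
The invariant $\alpha(X)$ is the infimum of $\operatorname{lct}(X;D)$ over effective $D\sim_{\mathbb Q}-K_X$. We use the following facts.

**(F1)** $X$ is K-semistable if and only if $\delta(X)\ge1$, and K-stable if and only if $\delta(X)>1$ [BJ, LXZ]. A Kähler–Einstein Fano variety is K-polystable [Be].

**(F2)** (Noether–Fano; see [CS, Theorem 1.26].) A Fano variety of Picard number one is superrigid if $(X,\lambda\mathcal M)$ is canonical for every mobile linear system $\mathcal M$ with $\lambda\mathcal M\sim_{\mathbb Q}-K_X$.

In the next two facts, $v$ is a positive multiple of a divisorial valuation, with centre $C$ on a smooth variety.

**(F3)** If $P\in C$ is a closed point and $g$ is regular at $P$, then $v(g)\le\operatorname{mult}_P(g)\,A(v)$ [La, Proposition 9.5.13].

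**(F4)** If $u_1,\dots,u_c$ is a regular system of parameters at the generic point of $C$, then $A(v)\ge\sum v(u_i)$. Equality holds if and only if $v$ is monomial in $u_1,\dots,u_c$ [JM, §5].

We write $\{\lambda\}$ for the fractional part of a number $\lambda$.

## 3. The varieties

Give $x,y,z_1,\dots,z_n$ the weights $1,I,a_1,\dots,a_n$, and put $d=1+\sum a_i$. The variety $X=X_n$ is defined by a polynomial of degree $d$ of the form
$$F=x^d+y^\nu\xi+f(z_1,\dots,z_n),$$
where $\xi$ is one of the coordinates.

**Dimension 4.** Take $I=5$, $(a_i)=(44,54,198,297)$, $d=594$, and
$$y^\nu\xi=y^{108}z_2,\qquad f=z_1^9z_3+z_2^{11}+z_3^3+z_4^2 .$$

**Dimension 5.** Take $I=7$, $(a_i)=(90,104,585,1560,2340)$, $d=4680$, and
$$y^\nu\xi=y^{585}z_3,\qquad f=z_1^{52}+z_2^{45}+z_3^8+z_4^3+z_5^2 .$$

**Dimension $n\ge6$.** We choose an integer $N$, a divisor $I$ of $N+1$, and divisors $b_3,\dots,b_n$ of $N$ with $\sum b_i=N-1$ and $b_n=N/2$.

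- For $n=6$, take $N=120$, $I=11$, $(b_i)=(15,20,24,60)$.
- For $n=7$, take $N=120$, $I=11$, $(b_i)=(5,10,20,24,60)$.
- For $n\ge8$ we use Sylvester's sequence $s_1=2$, $s_{j+1}=s_1\cdots s_j+1$, a familiar source of extreme examples (cf. [ETW]). Put $r=\lfloor (n-2)/3\rfloor\ge2$ and $M=s_1\cdots s_r$, so that $\sum_{j\le r}M/s_j=M-1$. Take
$$N=M^3,\qquad I=M^2-M+1.$$
The $b_i$ are the $3r$ numbers $M/s_j,\ M^2/s_j,\ M^3/s_j$, whose sum is $M^3-1$. If $n=3r+3$, replace the entry $M/2$ by $M/3,M/6$. If $n=3r+4$, replace it by $M/6,M/6,M/6$.

Now put $a_1=a_2=N$ and $a_i=(2N+1)b_i$ for $i\ge3$. Then $d=N(2N+1)\equiv1\pmod I$, and we take
$$y^\nu\xi=y^{(d-1)/I}x,\qquad f=z_1^{2N+1}+z_2^{2N+1}+\sum_{i\ge3}z_i^{N/b_i}.$$

For $n\ge8$, induction on $r$ gives $M-1\ge2^{2^{r-1}}$. Hence
$$I>(M-1)^2\ge2^{2^r}\ge3r+6\ge n+2. \tag{1}$$
So $I=n+1$ for $n=4$, and $I>n+1$ for all $n\ge5$.

The proof uses the following properties.

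**(P1)** *Both $F$ and $f$ have the origin as their only critical point. The variable $z_n$ occurs only in the term $z_n^2$.*

Indeed, $F$ and $f$ are sums of polynomials of the forms $u^p$ and $u^p+uw^q$ in disjoint sets of variables.

**(P2)** *We have $a_i\ge a_1\ge4I$ and $a_1\equiv-1\pmod I$. Every $a_i\ne a_1$ equals $uI+u'a_1$ for some integers $u\ge1$, $u'\ge0$.*

For $n=4$, use $54=44+10$ and that $a_3,a_4$ are multiples of $99=44+55$. For $n=5$, use $104=90+14$ and that $a_3,a_4,a_5$ are multiples of $195=90+105$. For $n\ge6$, use $2N+1=N+(N+1)$.

**(P3)** *All $a_i$ are prime to $I$. The weights of the $n$ variables other than $y$ and $\xi$ split into two nonempty groups, each with sum divisible by $I$.*

For $n=4$ the groups are $\{1,44\}$ and $\{198,297\}$. For $n=5$ they are $\{1,90\}$ and $\{104,1560,2340\}$. For $n\ge6$, each $a_i$ divides $d$, and $I$ divides $d-1=\sum a_i$. So it suffices to give one group. For $n=6,7$, take the weights with $b_i=20,24$. For $n\ge8$, take $a_1$ and the weights with $b_i=M^2/s_j$. Their sum is congruent to $-1-M(M-1)=-I$.

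**(P4)** *For $n\ge5$ we have $f=\sum z_i^{p_i}$, with $p_1\ge6I$ and $p_i\notin\{2,4\}$ for $i<n$.*

### Basic geometry

Let $R=\mathbb C[x,y,z]/(F)$ and $Y=\operatorname{Spec}R\setminus\{0\}$, so that $X=Y/\mathbb G_m$. By (P1), $Y$ is smooth of dimension $n+1$, and the subscheme
$$W=\{x=y=0\}\subset Y$$
is smooth of codimension two. It is irreducible, because a weighted homogeneous polynomial in at least three variables with an isolated critical point is irreducible.

By (P3), $\mathbb G_m$ acts freely outside $W$ and the $y$-axis. Thus $X$ is quasi-smooth and well-formed.

The ring $R$ is factorial by Grothendieck's theorem on isolated hypersurface singularities of dimension at least four. So every effective Weil divisor on $X$ has the form $\operatorname{div}(g)$ with $g\in R$ homogeneous. The divisor $H=\operatorname{div}(x)$ is prime, and
$$\operatorname{Cl}(X)=\mathbb Z H,\qquad -K_X\sim IH .$$

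Outside the image of $W$, the only singular point of $X$ is $P_y=(0:1:0:\dots:0)$. It is a $\mu_I$-quotient singularity with the weights listed in (P3). For every nontrivial element of $\mu_I$, each of the two groups contributes a positive integer to its age. By the Reid–Tai criterion [Re], $P_y$ is Gorenstein and terminal.

## 4. Valuations and multiplicities

Let $E$ be a prime divisor over $X$, and put $A=A_X(E)$. For homogeneous $g\in R$, set $v(g)=\operatorname{ord}_E\operatorname{div}(g)$. For arbitrary $g$, take the minimum over its homogeneous components. Then $v$ is a rational multiple of a divisorial valuation over $Y$. Its centre $C\subset Y$ is the cone over the centre of $E$, and
$$A_Y(v)=A .$$

To see this, choose a coordinate $\zeta$ that does not vanish identically on the centre of $E$, and let $U=\{\zeta=1\}\subset Y$. Over $\{\zeta\ne0\}$, the map $U\to X$ is finite and étale in codimension one, and the action map $U\times\mathbb G_m\to Y$ is finite and étale. Extend $\operatorname{ord}_E$ to $U$, take the product with $\mathbb G_m$, and restrict to $Y$. The result is $v$, and each step preserves log discrepancy (see the proof of [KM, Proposition 5.20]).

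Put $\theta=v(x)$. For homogeneous $g\neq0$, the quotient $g/x^{\deg g}$ is a rational function on $X$. Also $K_X+IH\sim0$. Therefore
$$v(g)\equiv\theta\deg g,\qquad A\equiv I\theta\pmod{\mathbb Z}. \tag{2}$$

For $(x_0,y_0)\in\mathbb C^2$, define the slice
$$V(x_0,y_0)=\{F(x_0,y_0,z)=0\}\subset\mathbb A^n .$$
It is integral, because the top-degree part $f$ of its equation is irreducible. Note that $W=V(0,0)\setminus\{0\}$.

**Lemma 1.** *Let $V=V(x_0,y_0)$ and $P\in V$. Let $h\in\mathbb C[z]$ be a polynomial of weighted degree at most $e$, not necessarily homogeneous, with $h|_V\ne0$. Suppose that near $P$ the scheme $V$ is cut out in a smooth variety $Z$ by $\dim Z-\dim V$ equations. Then every regular function $\tilde h$ on $Z$ that restricts to $h$ satisfies*
$$\operatorname{mult}_P\tilde h\le \frac{2e}{a_1}\le\frac e{2I}.$$

*Proof.* The equation of $V$ is $z_n^2+\phi(z_1,\dots,z_{n-1})=0$, where $\phi$ has weighted degree at most $2a_n$. Reduce $h$ to the form $h_0+z_nh_1$, with $h_0,h_1$ independent of $z_n$. The norm $G=h_0^2+\phi h_1^2$ is nonzero and has weighted degree at most $2e$. So its ordinary degree is at most $2e/a_1$.

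Choose a line $L\subset\mathbb A^{n-1}$ through the projection of $P$ with $G|_L\ne0$. The coordinate ring of the preimage of $L$ in $V$ is free of rank two over $\mathbb C[L]$. Multiplication by $h$ has determinant $G|_L$, so its cokernel has dimension $\deg G|_L\le 2e/a_1$.

Thus $\tilde h$, the equations of $V$ and the $n-2$ equations of $L$ are $\dim Z$ functions with intersection multiplicity at most $2e/a_1$ at $P$. This intersection multiplicity is at least $\operatorname{mult}_P\tilde h$. ∎

## 5. The support theorem

**Proposition 2.** *Let $E$ be an exceptional prime divisor over $X$. Then $A>1$. Moreover, there is a prime divisor $T_E\subset X$, contained in a member of the pencil $\langle x^I,y\rangle$, such that*
$$v(g)\le\frac eI\,(A-1) \tag{3}$$
*for every nonzero homogeneous $g\in R$ of degree $e$ whose divisor does not contain $T_E$.*

### Step 1. Centres not contained in $W$

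Suppose there is a point $P=(x_0,y_0,z_0)\in C\setminus W$. Its image in $X$ is either a smooth point or the Gorenstein terminal point $P_y$. Hence $A\ge2$.

Every $\mathbb G_m$-orbit meets $V(x_0,y_0)$ in a finite set. So the closure $T_E$ of the image of $V(x_0,y_0)$ in $X$ is a prime divisor. It lies in $\{y_0x^I=x_0^Iy\}$. If $\operatorname{div}(g)$ does not contain $T_E$, then Lemma 1 with $Z=Y$ and (F3) give
$$v(g)\le\frac e{2I}A\le\frac eI(A-1).$$

### Step 2. Set-up for centres in $W$

From now on $C\subset W$, so $\theta>0$. We take $T_E=H$.

If $v(y-cx^I)>I\theta$ for some $c\in\mathbb C$, put $t=y-cx^I$. Otherwise put $t=y$. Let $\beta=v(t)>0$. By this choice,
$$\text{if }\beta=I\theta,\text{ then }v(t/x^I-c)=0\text{ for every }c\in\mathbb C. \tag{4}$$

The functions $x,t$ cut out $W$, so they are part of a regular system of parameters at $C$. Put $B=A-\beta$. By (2), $B$ is an integer, and by (F4), $B\ge\theta>0$. Hence $A\ge1+\beta>1$.

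Write
$$g=\sum x^it^jh_{ij}(z),$$
where $h_{ij}$ is homogeneous of degree $e-i-Ij$ and has degree at most one in $z_n$. A nonzero polynomial in $z$ of degree at most one in $z_n$ does not vanish identically on $W$.

Since $x\nmid g$, some $h_{0j}$ is nonzero. Let $j_0$ be the least such $j$. Then $Ij_0\le e$.

### Step 3. The case $B\ge2$

Write $(\theta,\beta)=\tau(p,q)$ with $p,q$ coprime positive integers. Choose integers $p',q'$ with $pq'-qp'=1$. Let $\tilde Y$ be the base change of $(x,t)\colon Y\to\mathbb A^2$ by the birational morphism
$$\mathbb A^1_s\times\mathbb G_{m,\sigma}\to\mathbb A^2,\qquad x=s^p\sigma^{p'},\quad t=s^q\sigma^{q'} .$$
The map $(x,t)$ is smooth along $W$, so $\tilde Y$ is smooth along $\{s=0\}=W\times\mathbb G_m$.

We have $s=x^{q'}/t^{p'}$ and $\sigma=t^p/x^q$. Hence $v(s)=\tau$ and $v(\sigma)=0$, and $v$ has a centre $\tilde C\subset W\times\mathbb G_m$ on $\tilde Y$. The Jacobian of $\tilde Y\to Y$ is a unit times $s^{p+q-1}$, so
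$$A_{\tilde Y}(v)=A-\theta-\beta+\tau\le B .$$

Let $m=\min\{pi+qj:h_{ij}\ne0\}$ and write $g=s^m\tilde g$. Then $\tau m\le j_0\beta\le e\beta/I$. For $(P,\sigma_0)\in\tilde C$, the restriction of $\tilde g$ to $\{s=0,\ \sigma=\sigma_0\}=W$ is
$$h=\sum_{pi+qj=m}\sigma_0^{\,p'i+q'j}\,h_{ij}.$$
We can choose the point so that $h\neq0$.

- If $\beta\ne I\theta$, the summands have distinct degrees, so any point works.
- If $\beta=I\theta$, then $\sigma=t/x^I$ is nonconstant on $\tilde C$ by (4). The exponents $p'i+q'j$ are distinct, so a general point works.

Lemma 1 with $Z=\tilde Y$ and (F3) now give
$$v(g)=\tau m+v(\tilde g)\le\frac eI\Big(\beta+\frac B2\Big)\le\frac eI(\beta+B-1).$$
This is (3).

### Step 4. The case $B=1$: the valuation is monomial

Complete $x,t$ to a regular system of parameters $x,t,u_1,\dots,u_c$ at $C$, with the $u_i$ homogeneous. Let $\gamma=\exp(2\pi\sqrt{-1}\,\theta)\in\mathbb G_m$. By (2), $\gamma$ acts trivially on every coordinate that does not vanish identically on $C$. So $\gamma$ fixes $C$ pointwise.

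The residue form on $Y$ is a nowhere vanishing top-degree form of weight $I$. Hence $\gamma$ acts with determinant $\gamma^I$ on the cotangent space of $Y$ at a general point of $C$. The eigenvalues are $\gamma$, $\gamma^I$, the $\gamma^{\deg u_i}$, and copies of $1$. By (2), it follows that $\theta+\sum v(u_i)$ is a positive integer.

By (F4), this integer is at most $A-\beta=1$. So it equals $1$, and $v$ is monomial in $x,t,u_1,\dots,u_c$. This holds for every homogeneous choice of the $u_i$.

In particular $0<v(u_i)<1$, so $\gamma^{\deg u_i}\ne1$. Thus $C$ is a component of the fixed scheme $W^\gamma$. This scheme is smooth, because $W$ is smooth and $\gamma$ has finite order.

Let $J=\{i:\theta a_i\in\mathbb Z\}$, and let $J'$ be its complement in $\{1,\dots,n\}$. Let $f_J$ be obtained from $f$ by setting $z_i=0$ for all $i\in J'$. Then $W^\gamma=\{f_J=0\}\subset\mathbb A^J\setminus\{0\}$. If $f_J\ne0$, we obtain the following description.

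> $(*)$ We have $|J|\ge2$, and $f_J$ has an isolated critical point. The centre $C$ is defined in $\mathbb A^J\setminus\{0\}$ by an irreducible factor $\ell$ of $f_J$. The $z_i$ with $i\in J'$ form a regular system of parameters of $\mathcal O_{W,C}$.

If $f_J=0$, then $n=4$, $J=\{1\}$, and $C$ is the $z_1$-axis. In this case we redefine $J=\{1,3\}$ and $J'=\{2,4\}$. Then $(*)$ holds with $\ell=z_3$.

In all cases $v$ is monomial in $x$, $t$ and $(z_i)_{i\in J'}$, and
$$\theta+\sum_{i\in J'}v(z_i)=1,\qquad v(z_i)=\{\theta a_i\}\quad(i\in J'). \tag{5}$$

### Step 5. The case $B=1$: bounds on the weights

Let $\varepsilon\in(0,1]$ be congruent to $I\theta$ modulo $\mathbb Z$, and put $\rho=\varepsilon/I$. Then $\rho\le\theta$, and $\rho\le\beta/I$ by (2).

Either $1\in J'$ or $\theta a_1\in\mathbb Z$. So (5) shows that $\theta+\{\theta a_1\}$ lies in $(0,1]$. Since $I\mid a_1+1$, this number is congruent modulo $\mathbb Z$ to the positive number $(a_1+1)\rho$. Hence
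$$\{\theta a_1\}\le(a_1+1)\rho-\theta\le a_1\rho .$$

If $a_i\ne a_1$, write $a_i=uI+u'a_1$ as in (P2). The number $u\varepsilon+u'\{\theta a_1\}$ is positive, congruent to $\theta a_i$, and at most $a_i\rho$. We conclude that
$$v(z_i)\le a_i\rho\quad\text{for all } i\in J', \tag{6}$$
$$1\le a_i\rho\quad\text{if }\theta a_i\in\mathbb Z\text{ and }a_i\ne a_1. \tag{7}$$

Let $w$ be the monomial valuation on $\mathcal O_{W,C}$ with $w(z_i)=v(z_i)$ for $i\in J'$. It is trivial if $J'=\emptyset$.

**Claim.** *Every homogeneous $h\in\mathbb C[z]$ with $h|_W\ne0$ satisfies $w(h)\le\rho\deg h$.*

The Claim implies (3). Indeed, in the power series expansion of $g$ at $C$, the coefficient of $x^0t^{j_0}$ is the expansion of $h_{0j_0}|_W$. Since $v$ is monomial,
$$v(g)\le j_0\beta+w(h_{0j_0})\le j_0\beta+(e-Ij_0)\rho\le\frac eI\beta=\frac eI(A-1).$$

### Step 6. Proof of the Claim

Below, $\mathbf m$ denotes a monomial in the variables $(z_i)_{i\in J'}$. By (6), $w(\mathbf m)\le\rho\deg\mathbf m$.

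**Suppose $f_J$ is irreducible.** Consider the homogeneous representatives $\sum\mathbf m\,c_{\mathbf m}(z_J)$ of $h$ modulo $f$. Choose one that maximizes $\lambda=\min\{w(\mathbf m):c_{\mathbf m}\ne0\}$.

If every $c_{\mathbf m}$ with $w(\mathbf m)=\lambda$ were divisible by $f_J$, then replacing this factor by $f_J-f$ would increase $\lambda$. So one of these coefficients is nonzero on $C$. Hence $w(h)=\lambda\le\rho\deg h$.

**Suppose $f_J$ is reducible.** Then $|J|=2$ by $(*)$. If $n=4$, then $J=\{1,3\}$: the pairs inside $\{2,3,4\}$ give irreducible binomials, and the pairs $\{1,2\}$, $\{1,4\}$ violate $(*)$. So for every $n$ we can write
$$f=f_J+\sum_{i\in J'}z_i^{p_i}.$$

Put $\mu=\min_{i\in J'}p_iv(z_i)$, and let $k$ be an index attaining the minimum. Let $\Phi$ be the sum of the terms $z_i^{p_i}$, $i\in J'$, of value $\mu$. The function $f_J/\ell$ is a unit at $C$. Hence $w(\ell)=\mu$, and the initial form of $\ell$ in
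$$\operatorname{gr}_w\mathcal O_{W,C}=\mathbb C(C)[z_i:i\in J']$$
is a nonzero scalar multiple of $\Phi$.

Modulo $f$, write $h=\sum\mathbf m\,\ell^{e_{\mathbf m}}c_{\mathbf m}(z_J)$, where $\ell\nmid c_{\mathbf m}$ and each $\mathbf m$ has degree less than $p_k$ in $z_k$. The polynomials $\mathbf m\Phi^{e_{\mathbf m}}$ have distinct leading monomials in a lexicographic order with $z_k$ first. So they are linearly independent, and
$$w(h)=\min_{\mathbf m}\big(w(\mathbf m)+e_{\mathbf m}\mu\big).$$
It therefore suffices to prove
$$\mu\le\rho\deg\ell . \tag{8}$$

*(a) The case $n=4$.* Here $\ell$ is $z_3$ or $z_3^2+z_1^9$, so $\deg\ell\ge198$. We have $44\theta\in\mathbb Z$. Thus $44\varepsilon\in\mathbb Z$ and $v(z_4)=\{297\theta\}\le\frac34$.

If $\varepsilon\ge\frac2{44}$, then
$$\mu\le2v(z_4)\le\tfrac32<\tfrac95\le198\rho.$$
If $\varepsilon=\frac1{44}$, then $\theta=\frac9{44}$ and $v(z_2)=\{54\theta\}=\frac2{44}$. So
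$$\mu\le11v(z_2)=\tfrac12<\tfrac9{10}=198\rho.$$

In the remaining cases $n\ge5$. Every $a_i$ then divides $d$, so $\theta d\in\mathbb Z$. Hence $p_iv(z_i)$ is a positive integer for every $i\in J'$.

*(b) The case $J=\{i,j\}$ with $n\notin J$.* Here $v(z_n)=\frac12$, so $\mu=1$. Also $\deg\ell\ge\max(a_i,a_j)$. If $a_i$ or $a_j$ differs from $a_1$, then (8) follows from (7).

Otherwise $n\ge6$, $J=\{1,2\}$ and $N\theta\in\mathbb Z$. By (5),
$$0<\theta\le1-\sum_{l\ge3}\frac1{p_l}=\frac1N .$$
Thus $\theta=1/N$. Since $I<N$, we get $\rho=1/N$, and (8) follows from $\deg\ell\ge N$.

*(c) The case $J=\{j,n\}$.* Since $z_j^{p_j}+z_n^2$ is reducible, $p_j$ is even and $\deg\ell=d/2$. By (P4), $p_j\ge6$. By (5),
$$1>\mu\sum_{i\in J'}\frac1{p_i}=\mu\Big(\frac12-\frac1{p_j}-\frac1d\Big)>\frac\mu4 .$$
So $\mu\le3$, and it suffices to show $d\rho\ge6$.

If $a_j\ne a_1$, then (7) gives $d\rho=p_ja_j\rho\ge6$. If $a_j=a_1$, then $\theta a_1\in\mathbb Z$, so $\varepsilon\ge1/a_1$. By (P4), $d\rho\ge p_1/I\ge6$.

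This proves (8), the Claim and Proposition 2. ∎

## 6. Proof of the Theorem

**Superrigidity.** By Proposition 2, $X$ is terminal. So it is a Fano variety of Picard number one and index $I$.

Let $\mathcal M\subset|eH|$ be a mobile linear system, and let $E$ be exceptional over $X$. A general member of $\mathcal M$ does not contain $T_E$. By (3),
$$\frac Ie\operatorname{ord}_E\mathcal M\le A_X(E)-1 .$$
Thus $(X,\frac Ie\mathcal M)$ is canonical, and $X$ is superrigid by (F2).

**Failure of K-polystability.** Since $-K_X\sim IH$, we have $\alpha(X)\le1/I$. Moreover,
$$S(H)=\frac1{I^n}\int_0^I(I-\lambda)^n\,d\lambda=\frac I{n+1},\qquad\text{so}\qquad\delta(X)\le\frac{n+1}I .$$
By (F1), $X_4$ is not K-stable, and $X_n$ is not K-semistable for $n\ge5$. Together with (1), this also proves part 3.

A superrigid variety is not birational to a product $\mathbb P^1\times Z$. So the linear algebraic group $\operatorname{Aut}(X)$ contains neither $\mathbb G_a$ nor $\mathbb G_m$, and is finite. For such a variety K-polystability is equivalent to K-stability. Hence no $X_n$ is K-polystable, and none has a Kähler–Einstein metric.

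**Exact values for $n=4,5$.** In these cases $\hat H=\{x=0\}\subset Y$ is smooth. Let $D=\operatorname{div}(g)\in|eH|$, with $e>0$, be a divisor not containing $H$. In $R/(x)$, write $g=y^jg'$ with $y\nmid g'$.

The function $g'$ is nonzero on every slice $V(0,y_0)$. For $y_0=0$ this holds because $y\nmid g'$. For $y_0\ne0$ it follows from homogeneity. Lemma 1 with $Z=\hat H$ gives, at every $P\in\hat H$,
$$\operatorname{mult}_P(g|_{\hat H})\le j+\frac{e-Ij}{2I}\le\frac eI .$$

Let $0<c<(I-1)/e$ be rational. By (F3) and inversion of adjunction on $Y$ [KM, Theorem 5.50], the pair $(X,H+cD)$ is plt near $H$. Since $-(K_X+H+cD)$ is ample, the Kollár–Shokurov connectedness theorem shows that its non-klt locus is exactly $H$. So the pair is plt everywhere. Letting $c\to(I-1)/e$, we obtain
$$\frac{\operatorname{ord}_ED}e\le\frac{A_X(E)-\operatorname{ord}_EH}{I-1} \tag{9}$$
for every prime divisor $E$ over $X$.

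It follows that $\operatorname{ord}_E\Delta\le A_X(E)$ for every effective $\Delta\sim_{\mathbb Q}H$. Thus $\alpha(X)=1/I$.

For $\delta$ we use the method of Abban and Zhuang [AZ]. Choose a basis of $H^0(X,-mK_X)$ compatible with the filtrations given by both $H$ and $E$. Let $D_m\sim_{\mathbb Q}-K_X$ be $\frac1m$ times the average of the divisors of its elements. By [BJ], $\operatorname{ord}_ED_m\to S(E)$ and $\operatorname{ord}_HD_m\to I/(n+1)$ as $m\to\infty$ through sufficiently divisible integers.

Apply (9) to the part of $D_m$ not supported on $H$, and pass to the limit. Since $n\le I-1$, we get
$$S(E)\le\frac I{n+1}\operatorname{ord}_EH+\frac{nI}{n+1}\cdot\frac{A_X(E)-\operatorname{ord}_EH}{I-1}\le\frac I{n+1}A_X(E).$$
Hence $\delta(X)=(n+1)/I$. This equals $1$ for $n=4$ and $\frac67$ for $n=5$. ∎

**Remark.** Since $X_n$ is not birationally ruled, it contains no open subset of the form $\mathbb A^1\times Z$. It was conjectured in [CPPZ, Conjecture 1.32] that a klt Fano variety without anticanonical polar cylinders is K-polystable, and [KKW] disproved this with klt surfaces. The $X_n$ are terminal counterexamples of Picard number one in every dimension $n\ge4$.
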